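\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\rr{{\mathbb R}}
\def\rn{{\mathbb R^n}}
\def\ez{\varepsilon}
\def\E{{\mathcal E}}

\title{\Large\bf A universal energy gap \& sharp Liouville property for semilinear
elliptic equations in $\mathbb R^n$ with arbitrary nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\begin{minipage}{13.5cm}\small
\noindent{\bf Abstract.}\quad
Let $n\ge2$ and let $f$ be any locally Lipschitz function. For a nonconstant bounded solution of
$-\Delta u=f(u)$ in $\rn$, let $\Theta(u)$ be its energy density at infinity and $\sigma(u)$ the
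surface tension of its range. We prove that
\begin{itemize}
\item either $u$ is a monotone function of one Euclidean variable and $\Theta(u)=\sigma(u)$,
\item or $\Theta(u)>(1+\ez)\sigma(u)$, where $\ez>0$ depends only on $n$.
\end{itemize}
The solution need not be stable, and nothing is assumed about the sign or the zeros of $f$.
Such a gap was known for nondegenerate double wells \cite{w17}. As applications we obtain, for every
$f$, a Liouville property with the optimal constant and the one-dimensional symmetry, when $n\le7$,
of bounded solutions that minimize the energy outside a compact set.
\end{minipage}
\end{center}

\section{Introduction}

Let $n\ge2$ and write $m=n-1$. For a locally Lipschitz function $f\colon\rr\to\rr$, this paper concerns
bounded solutions $u\in C^2(\rn)$ of
\begin{equation}\label{eq}
-\Delta u=f(u)\quad\text{in }\rn .
\end{equation}
Suppose that $u$ is nonconstant, let $F'=f$, and put
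$$a=\inf u,\qquad b=\sup u,\qquad W=\max_{[a,b]}F-F .$$
Then $\Delta u=W'(u)$ and $\min_{[a,b]}W=0$. The associated energy is
$$\E(u;\Omega)=\int_\Omega e(u)\,dx,\qquad e(u)=\tfrac12|Du|^2+W(u).$$
Let $\omega$ be the volume of the unit ball of $\rr^m$. By Modica \cite{m85,m89}, the ratio
$\Theta(y,r)=\E(u;B_r(y))/(\omega r^m)$ is nondecreasing in $r$. We call
$$\Theta(u)=\lim_{r\to\infty}\Theta(y,r)\in(0,\infty]\qquad\text{and}\qquad
\sigma=\sigma(u)=\int_a^b\sqrt{2W(t)}\,dt$$
the \emph{density at infinity} (it does not depend on $y$) and the \emph{surface tension}.
A \emph{planar layer} is a solution that is a strictly increasing function of $x\cdot\nu$ for some unit vector
$\nu$. Planar layers satisfy $\Theta(u)=\sigma(u)$.

A main goal in the study of \eqref{eq} is to find estimates and Liouville theorems that do not depend on
$f$. For stable solutions, the radial case is due to Villegas \cite{v07}. When $f\ge0$, the estimates of
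Cabr\'e, Figalli, Ros-Oton and Serra \cite{cf} led to the Liouville theorems of Dupaigne and Farina
\cite{df} for $n\le10$ and of Peng, Zhang and Zhou \cite{pzz} for $n\ge10$. Recently Huang, Zhou and Zou
\cite{hzz} allowed $f$ to change sign, under growth conditions on the negative part of $f(u)$ which exclude
planar layers.

Once layers are allowed, the expected conclusion is no longer that $u$ is constant, but that it is
one-dimensional, as in De Giorgi's conjecture. For monotone solutions in $\rr^3$, Alberti, Ambrosio and
Cabr\'e \cite{aac} proved this for every $f\in C^1$, extending \cite{ac}. In higher dimensions the basic
results are the flatness theorem of Savin \cite{s09} for minimizers and the following
counterpart of Allard's theorem, in which minimality is not needed.

\begin{thm}[Wang \cite{w17}]\label{wang}
Let $f(t)=t-t^3$. There is $\ez>0$ such that every nonconstant bounded solution of \eqref{eq} with
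$\Theta(u)\le(1+\ez)\sigma(u)$ is a planar layer.
\end{thm}

Theorem \ref{wang} is the last step in the recent proof of De Giorgi's conjecture in $\rr^8$ \cite{oai}; see
\cite{cfffs,llw} for $\rr^4$. The arguments of \cite{s09,w17} are carried out for potentials with two
nondegenerate wells. For wells that degenerate like a power, density estimates for minimizers were
obtained in \cite{dfv,sz}. A general $f$ is much worse. The wells may be flat to infinite order, and
infinitely many stable constants may accumulate at them (see the Appendix). There is then no spectral gap,
no exponential decay, and no comparison principle near the wells.

Our main result is that the gap holds for every nonlinearity, with a constant that does not depend on it.

\begin{thm}\label{main}
For each $n\ge2$ there is $\ez=\ez(n)>0$ with the following property. Let $f$ be locally Lipschitz and let
$u$ be a nonconstant bounded solution of \eqref{eq}. If
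\begin{equation}\label{gap}
\Theta(u)\le(1+\ez)\,\sigma(u),
\end{equation}
then $u$ is a planar layer. In particular $\Theta(u)\ge\sigma(u)$ for every nonconstant bounded solution,
with equality only for planar layers.
\end{thm}

Modica's monotonicity shows that solutions with energy $o(R^{n-1})$ are constant.
Theorem \ref{main} gives the exact threshold.

\begin{cor}\label{liou}
Let $W\in C^{1,1}([-1,1])$ vanish at $\pm1$ and be positive in between. If $\Delta u=W'(u)$ in $\rn$,
$|u|\le1$, and
$$\liminf_{R\to\infty}\frac{\E(u;B_R)}{\omega R^{n-1}}<\int_{-1}^1\sqrt{2W(t)}\,dt,$$
then $u$ is constant.
\end{cor}

As a further application we obtain the following symmetry result. We say that $u$ \emph{minimizes outside}
a compact set $\mathcal K$ if its energy cannot be lowered by perturbations with compact support in
$\rn\setminus\mathcal K$. It is enough to use competitors with values in $[a,b]$.

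\begin{thm}\label{sym}
Let $f$ be locally Lipschitz. A nonconstant bounded solution of \eqref{eq} is a planar layer in each of
the following cases:
\begin{enumerate}
\item[\rm(i)] $n\le7$ and $u$ minimizes outside a compact set;
\item[\rm(ii)] $n\le8$, $u_{x_n}>0$, and each of the limits $u^\pm=\lim_{x_n\to\pm\infty}u$ is a constant or
a planar layer.
\end{enumerate}
\end{thm}

\begin{rem}
(i) Necessarily $\ez(n)<1$: the solution $\sqrt2/\cosh x_1$ for $f(t)=t^3-t$ has $\Theta=2\sigma$. We do not
determine the best value of $\ez(n)$. The dimensions in Theorem \ref{sym} are optimal by \cite{lww,dkw}.

(ii) We do not classify bounded stable solutions for general $f$. Theorem \ref{main} reduces that problem to
the energy estimate \eqref{gap}.
\end{rem}

Below, $C$ denotes a positive constant depending only on $n$, unless stated otherwise. We write
$x=(x',x_n)$, and $B'_r$ for balls in $\rr^m$.

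\subsection{Ideas of the proofs}

The proof never estimates $u$ near the wells. That part of the range is handled by a radial barrier, which can
touch a solution only at values away from the wells. Put $c=(a+b)/2$ and
$$z(t)=\int_c^t\frac{ds}{\sqrt{2W(s)}},\qquad a<t<b .$$

\begin{lem}\label{bar}
Let $W\in C^{1,1}([a,b])$ satisfy $W(a)=0$ and $W>0$ in $(a,b)$, and let $\delta\in(0,1)$. There is a compact
interval $I\subset(a,b)$ and, for all large $\rho$, a nondecreasing $C^1$ function
$\gamma_\rho\colon(-\infty,\ell_\rho]\to(a,b]$, with $0<\ell_\rho\le\rho/2$, such that the following hold.
\begin{enumerate}
\item[\rm(i)] $\gamma_\rho$ is constant on $(-\infty,-\rho/2]$, and this constant tends to $a$ as
$\rho\to\infty$. On each compact subset of $(a,b)$, the inverse $z_\rho$ of $\gamma_\rho$ is $C^2$ for large $\rho$
and converges uniformly to $z$.
\item[\rm(ii)] Let $\Delta u=W'(u)$ and $a\le u\le b$ in $\rn$. If $u\le\gamma_\rho(|\cdot-y|-\rho)$ in
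$\overline{B_{\rho+\ell_\rho}(y)}$ with equality at a point $x$, then
\begin{equation}\label{touch}
u(x)\in I\qquad\text{and}\qquad\Delta(z_\rho(u))(x)\ge-2\delta/\rho .
\end{equation}
\end{enumerate}
\end{lem}

Barriers that fail to be supersolutions only in the middle of the range go back to Savin \cite{s09}. For general
$W$ the difficulty is that the profile may linger near a critical point for an uncontrolled length. We avoid this
by averaging over a parameter; see Section 2.

Suppose that $W$ vanishes at both $a$ and $b$. We call $I=[\alpha,\beta]\subset(a,b)$ \emph{$\delta$-adapted} if it is
symmetric about $c$, if Lemma \ref{bar} holds with this $I$ for both $W$ and $W(a+b-\cdot)$, and if
$\int_I\sqrt{2W}\ge(1-\delta)\sigma$. Every sufficiently large symmetric interval has these properties. We then write
\begin{equation}\label{not}
\Gamma=\{u\in I\},\qquad Z=z(u),\qquad L=1+\max_I|z| .
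\end{equation}
By sliding the barrier we show that each point of $\Gamma$ lies within a bounded distance of a place where $u$ is
close to a full layer. Together with the monotonicity formula, this gives flatness at all large scales, with a
constant independent of $f$.

\begin{lem}\label{flat}
There are $\ez_*(n)>0$ and $C_0(n)$ such that the following holds. Assume \eqref{gap} with $0<\ez\le\ez_*$. Then
$W(a)=W(b)=0$, $a<u<b$, and $z$ maps $(a,b)$ onto $\rr$. Moreover, let $I$ be $\delta$-adapted. After a
translation, $u(0)=c$, and for every large $R$ there is a unit vector $\nu(R)$ such that
\begin{equation}\label{caps}
u<\alpha\ \text{ in }\overline{B_R}\cap\{x\cdot\nu(R)<-\ez_1R\},\qquad
u>\beta\ \text{ in }\overline{B_R}\cap\{x\cdot\nu(R)>\ez_1R\},
\end{equation}
where $\ez_1=C_0\sqrt\ez$.
\end{lem}

The main step is an improvement of flatness. Only the radius $r_0$ depends on $f$, and this is harmless for entire
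solutions.

\begin{prop}\label{imp}
There are $\theta\in(0,\frac18)$ and $C_1$, depending only on $n$, and for each $K\ge1$ there are
$\delta\in(0,1)$ and $\ez_0\in(0,\ez_*]$, depending only on $n$ and $K$, with the following property. Let $u$ and $I$ be as in
Lemma \ref{flat}, with $\ez\le\ez_0$. For every $h_0>0$ there is $r_0$ such that, if $r\ge r_0$,
$h_0\le h\le\ez_0r$, and a unit vector $\nu$ satisfies
\begin{equation}\label{hyp}
\begin{gathered}
|x\cdot\nu-Z|\le h\ \text{ in }\Gamma\cap\overline{B_r},\qquad
|x\cdot\nu-Z|\le Kh\frac{|x|^2}{r^2}\ \text{ in }\Gamma\setminus\overline{B_r},\\
u(-r\nu/2)<\alpha,\qquad u(r\nu/2)>\beta,
\end{gathered}
\end{equation}
then there is a unit vector $\tilde\nu$ with $|\tilde\nu-\nu|\le C_1h/r$ and
$$|x\cdot\tilde\nu-Z|\le\theta^{3/2}h\quad\text{in }\Gamma\cap\overline{B_{\theta r}} .$$
\end{prop}

To prove it, in Section 4 we raise the barrier from below until it touches $u$. The height at which it stops is an almost
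superharmonic function of the horizontal position. Likewise, barriers lowered from above give an almost subharmonic function.
Since $\delta$ is small, the contact maps lose almost no measure. Thus most vertical lines carry both a lower and
an upper contact, and \eqref{gap} forces the two to belong to the same layer. So both functions are close to one
harmonic function, and no Harnack inequality is needed. The measure estimate for contact sets is the
Alexandrov--Bakelman--Pucci method, used for phase transitions in \cite{s09}. The idea of using it with an almost
sharp constant appears in Savin's work on minimal surfaces \cite{s18}.

Theorem \ref{main} and its applications are proved in Section 5.

\section{Proof of Lemma \ref{bar}}

\begin{proof}[Proof of Lemma \ref{bar}]
Let $M=\max_{[a,b]}\sqrt{2W}$. Choose $a<\alpha<c<\beta<b$ and a continuous $\varphi\ge0$ such that
$$\varphi=(2m+1)M+1\ \text{ on }[a,\alpha]\cup[\beta,b],\qquad\int_a^b\varphi<\delta\int_a^b\sqrt{2W}.$$
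Put $I=[\alpha,\beta]$ and let $q'=\varphi-\delta\sqrt{2W}$. Then $q(b)<q(a)$, and we normalize $q$ so that
$q(a)=2\kappa=-q(b)$ with $\kappa>0$. Note that
\begin{equation}\label{q}
q'\ge2mM+1\ \text{ on }[a,\alpha]\cup[\beta,b],\qquad q'\ge-\delta\sqrt{2W}\ \text{ on }[a,b].
\end{equation}
For $|\lambda|\le\kappa$ set $P_\lambda=W-(q+\lambda)/\rho$. Then $P_\lambda(a)<0$. For large $\rho$ we have
$P_\lambda>0$ on $[\alpha,b]$, because $W>0$ on $I$ and $q+\lambda<0$ on $[\beta,b]$. Let
$s_\lambda\in(a,\alpha)$ be the largest zero of $P_\lambda$. It tends to $a$ as $\rho\to\infty$, uniformly in
$\lambda$. By Fubini's theorem,
$$\int_{-\kappa}^\kappa\int_{s_\lambda}^b\frac{ds\,d\lambda}{\sqrt{2P_\lambda(s)}}
\le\sqrt{\frac\rho2}\int_a^b\int_{\{|\lambda|\le\kappa,\ \lambda<\rho W-q\}}
\frac{d\lambda\,ds}{\sqrt{\rho W(s)-q(s)-\lambda}}\le2(b-a)\sqrt{\kappa\rho}.$$
Hence for large $\rho$ we can fix $\lambda$ with $\int_{s_\lambda}^b(2P_\lambda)^{-1/2}\le\rho/2$. Define
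$$z_\rho(t)=\int_c^t\frac{ds}{\sqrt{2P_\lambda(s)}}\quad(s_\lambda\le t\le b),\qquad\ell_\rho=z_\rho(b).$$
Let $\gamma=\gamma_\rho$ be the inverse of $z_\rho$, extended to the left by the constant $s_\lambda$. Where
$\gamma>s_\lambda$ we have $\gamma'=\sqrt{2P_\lambda(\gamma)}$ and $\gamma''=W'(\gamma)-q'(\gamma)/\rho$. Thus
$\gamma\in C^1$ and (i) holds.

To prove (ii), write $v=\gamma(|\cdot-y|-\rho)$. If $v(x)=b$, then $x$ is a maximum point of $u$, so $Du(x)=0$. This contradicts
$u\le v$, since $\gamma'(\ell_\rho)>0$. So $x$ is an interior point and $Du(x)=Dv(x)$.

If $v(x)=s_\lambda$, then $Du(x)=0$ and $u\le u(x)$ on a closed ball containing $x$. Hence $D^2u(x)\le0$. This is
impossible, because $\Delta u(x)=P_\lambda'(s_\lambda)+q'(s_\lambda)/\rho>0$.

Therefore $s_\lambda<u(x)<b$, and $\zeta=z_\rho(u)$ touches $|\cdot-y|-\rho$ from below at $x$. At this point $|D\zeta|=1$ and
$\Delta\zeta\le m/|x-y|\le2m/\rho$, and the equation for $u=\gamma(\zeta)$ reads
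$$\gamma'(\zeta)\,\Delta\zeta=q'(u)/\rho .$$
So $q'(u(x))\le2m\gamma'<2mM+1$ for large $\rho$, and \eqref{q} gives $u(x)\in I$. On $I$ we have
$\sqrt{2P_\lambda}\ge\frac12\sqrt{2W}$ for large $\rho$. The second inequality in \eqref{q} now gives
\eqref{touch}.
\end{proof}

Fix a solution $u$ as in (ii). We call $y\in\rn$ \emph{admissible} (for the radius $\rho$) if
$$u<\gamma_\rho(|\cdot-y|-\rho)\quad\text{in }\overline{B_{\rho+\ell_\rho}(y)}.$$
Admissible points form an open set. If $y$ lies on its boundary, then there is a point $x$ as in Lemma
\ref{bar}(ii). We call such an $x$ a \emph{contact point}, and $N=(x-y)/|x-y|$ its \emph{normal}. A contact point satisfies
$u(x)\in I$ and $|x-y|=\rho+z_\rho(u(x))$. In the notation \eqref{not}, for large $\rho$ we get the sliding principle:
\begin{equation}\label{slide}
\text{admissibility is preserved along any path on which }\operatorname{dist}(y,\Gamma)>\rho+L .
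\end{equation}

Modify $f$ outside $[a,b]$ to make it globally Lipschitz, and let $g\colon\rr\to\rr$ solve
$$g''=W'(g),\qquad g(0)=c,\qquad g'(0)=\sqrt{2W(c)} .$$
Thus $g'^2=2W(g)$, and $g$ extends the inverse of $z$.

\begin{lem}\label{cont}
Let $x_j$ be contact points with normals $N_j$, for radii $\rho_j\to\infty$. If $N_j\to N$ and
$z(u(x_j))\to t$, then $u(x_j+w)\to g(N\cdot w+t)$ in $C^1_{\rm loc}(\rn)$.
\end{lem}

\begin{proof}
By elliptic estimates, each subsequence of $u(x_j+\cdot)$ has a further subsequence converging to a solution
$u_\infty$. By Lemma \ref{bar}(i), $u_\infty(w)\le g(N\cdot w+t)$ near $w=0$, with equality at $0$. The difference
of these two solutions solves a linear equation $\Delta\psi=V\psi$ with $V$ bounded. It vanishes near $0$ by the strong
maximum principle, and then everywhere by unique continuation.
\end{proof}

\section{Proof of Lemma \ref{flat}}

We use Modica's gradient bound \cite{m85}, in the form given for locally Lipschitz $f$ in
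\cite[Lemma 4.11]{fsv}: every bounded solution of \eqref{eq} satisfies
\begin{equation}\label{mod}
p:=W(u)-\tfrac12|Du|^2\ge0\quad\text{in }\rn .
\end{equation}
Since the tensor $e(u)\,{\rm Id}-Du\otimes Du$ is divergence free, we also have the monotonicity formula \cite{m89}
\begin{equation}\label{mono}
\omega\,\partial_r\Theta(y,r)=r^{-n}\int_{B_r(y)}p\,dx+r^{-m-2}\int_{\partial B_r(y)}((x-y)\cdot Du)^2\,d\mathcal H^m .
\end{equation}
In particular $\Theta(y,r)\le\Theta(u)$ for all $y$ and $r$.

By \eqref{mod}, $W>0$ in $(a,b)$. Indeed, if $W(t_0)=0$ for some $t_0\in(a,b)$, then $W'(t_0)=0$ and
$|Du|\le C_f|u-t_0|$. As $u$ takes the value $t_0$, it would be constant.

\begin{lem}\label{wells}
Suppose that $\Theta(u)<\infty$.
\begin{enumerate}
\item[\rm(i)] For $0<\tau<(b-a)/2$ and $\rho\ge1$ there is $d_0$ such that every ball of radius $d_0$ contains a ball of
radius $2\rho$ on which $u$ stays within $\tau$ of one zero of $W$ in $[a,b]$.
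\item[\rm(ii)] $W(a)=W(b)=0$, and some translates of $u$ converge to $g(N\cdot x)$ for a unit vector $N$.
\item[\rm(iii)] If $\Theta(u)<2\sigma$, then $g$ is an increasing bijection from $\rr$ to $(a,b)$, and $a<u<b$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Since $Du$ is bounded, each point at which $u$ has distance at least $\tau$ from the zeros of $W$ carries a
fixed amount of energy in the surrounding unit ball. If every ball of radius $2\rho$ in $B_{d_0}(y)$ contained such a
point, the energy in $B_{d_0}(y)$ would be at least a fixed multiple of $d_0^n$. For large $d_0$ this contradicts
$\Theta(y,d_0)\le\Theta(u)$. The zeros of $W$ lie in $\{a,b\}$, so by connectedness the same zero serves on the
whole ball.

(ii) By (i), after replacing $u$ by $a+b-u$ if necessary, $W(a)=0$ and $u$ is arbitrarily close to $a$ on
arbitrarily large balls. Hence $f(a)=0$, and admissible points exist for every large $\rho$. A point $y$ with
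$u(y)=c$ is not admissible. So contact points exist for every large $\rho$, and Lemma \ref{cont} shows that
translates of $u$ converge to $g(N\cdot x)$. Consequently $a\le g\le b$ and
$$\int_\rr g'^2\,dt\le\Theta(u).$$
As $W(a)=W'(a)=0$, the function $g$ increases on $(-\infty,0]$ from the limit $a$. For positive times, either it increases to
the limit $b$, or it reaches $b$ in finite time with zero derivative. In both cases $W(b)=0$.

(iii) In the second case $g$ is even about its maximum point, so $\int g'^2=2\sigma$. This is excluded. Hence we are
in the first case and $f(b)=0$. The strong maximum principle gives $a<u<b$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{flat}]
The first assertions follow from Lemma \ref{wells}. In particular, Section 2 applies to both $u$ and $a+b-u$.

\medskip\noindent{\bf Step 1.} We show that there is $r_1$ such that
\begin{equation}\label{pinch}
(1-\ez)\sigma\le\Theta(y,r)\le(1+\ez)\sigma\qquad\text{for all }y\in\Gamma,\ r\ge r_1 .
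\end{equation}
By Lemma \ref{cont} we can fix $r'$, and then a large $\rho$, such that $\Theta(x,r')\ge(1-\ez/2)\sigma$ at every
contact point $x$ of radius $\rho$, for $u$ or for $a+b-u$. Let $y\in\Gamma$. By Lemma \ref{wells}(i), for some $d_0$
independent of $y$, the ball $B_{d_0}(y)$ contains a point that is admissible for $u$ or for $a+b-u$. The point $y$ is admissible for
neither, since $\min\gamma_\rho<\alpha$. Moving along the segment between these points, we find a contact point $x$
with $|x-y|\le d_1:=d_0+2\rho$. For $r\ge r'+d_1$, monotonicity gives
$\Theta(y,r)\ge(1-d_1/r)^m(1-\ez/2)\sigma$. This proves \eqref{pinch}.

\medskip\noindent{\bf Step 2.} Place the origin at any point of $\Gamma$, and let $R\ge R_0$, where $R_0$ is large in terms
of $r_1$, $\ez$ and $L$. For $y\in\Gamma\cap\overline{B_R}$, integrate \eqref{mono} from $r_1$ to $2R$ and use
\eqref{pinch}. This gives
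$$\int_{B_R}((x-y)\cdot Du)^2\,dx\le C\ez\sigma R^{m+2}+C\sigma r_1^{m+2}\le C\ez\sigma R^{m+2}.$$
The same holds for $y=0$. Hence the matrix $A=\int_{B_R}Du\otimes Du\,dx$ satisfies
$Ay\cdot y\le C\ez\sigma R^{m+2}$. Integrating \eqref{mono} from $R$ to $2R$ also gives
$\int_{B_R}p\le C\ez\sigma R^m$. For small $\ez_*$ it follows that
$${\rm tr}\,A=\int_{B_R}(e(u)-p)\,dx\ge\tfrac12\sigma\omega R^m .$$
Let $\nu(R)$ be a unit eigenvector for the largest eigenvalue of $A$. Since $A\ge0$, we obtain
$$|y\cdot\nu(R)|\le C_0\sqrt\ez\,R=\ez_1R\qquad\text{for all }y\in\Gamma\cap\overline{B_R}.$$
Thus on each of the two caps in \eqref{caps}, either $u<\alpha$ throughout or $u>\beta$ throughout.

\medskip\noindent{\bf Step 3.} The radius $R_0$ does not depend on the choice of the origin in $\Gamma$. By Lemma
\ref{wells} we can choose the origin so that $u(0)=c$ and each of the sets $\{u<\alpha\}$ and $\{u>\beta\}$
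fills at least a third of $B_{R_0}$. Then the two caps are of opposite types at radius $R_0$. If they are of opposite types at
radius $R$, the same is true at every $R'\in[R,2R]$. Otherwise one of the two sets would have measure at most
$C\ez_1R^n$ in $B_{R'}$, while containing a cap of $B_R$. Choosing the sign of $\nu(R)$ gives \eqref{caps}.
\end{proof}

The upper cap at radius $R$ is disjoint from the lower cap at radius $R'$. Therefore
\begin{equation}\label{drift}
|\nu(R)-\nu(R')|\le C\ez_1\qquad\text{for }R_0\le R\le R'\le2R .
\end{equation}
We take $\ez_*$ so small that $\ez_1\le10^{-3}$ and the right side of \eqref{drift} is at most $1/10$.
Flatness at \emph{all} large scales allows us to bring barriers in from infinity.

\begin{lem}\label{corr}
In the setting of Lemma \ref{flat}, let $\rho$ be large. If $|y|\le2\rho$ and $u<\alpha$ in
$\overline{B_{\rho+L}(y)}$, then $y$ is admissible.
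\end{lem}

\begin{proof}
By \eqref{slide} it suffices to join $y$ to an admissible point by a path at distance more than $\rho+L$ from
$\Gamma$. Let $R=100\rho$ and $\nu=\nu(R)$. Since $u(y+\rho\nu)<\alpha$, \eqref{caps} gives
$y\cdot\nu\le\ez_1R-\rho<-\ez_1R$. Along the path $y-t\nu$, $0\le t\le R/2$, the distance to each point of
$\Gamma\cap B_R$ therefore increases, while the distance to $\partial B_R$ stays above $40\rho$.

Let $y_j=-2^{j-1}R\,\nu(2^jR)$ for $j\ge0$. The above path ends within $2\rho$ of $y_0$. By \eqref{caps}, $u<\alpha$ in the
ball of radius $0.4\cdot2^jR$ about $y_j$. By \eqref{drift}, $|y_j-y_{j+1}|\le0.3\cdot2^{j+1}R$. So we can continue the path
along segments through $y_0,y_1,y_2,\dots$. For large $j$, Lemma \ref{wells}(i) gives a ball of radius $2\rho$ within distance
$0.2\cdot2^jR$ of $y_j$ on which $u$ is as close as we wish to $a$ or $b$. The second option is excluded by
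$u<\alpha$. The center of this ball is admissible.
\end{proof}

\section{Proof of Proposition \ref{imp}}

We may assume that $\nu=e_n$. Let $\Lambda\ge400+36(K+4)$ be large and let $\delta$ be small; both will be chosen at
the end. Take $\ez_0\le\delta/\Lambda$, and set
$$\rho=\frac{r^2}{\Lambda h},\qquad\text{so that}\qquad r\le\delta\rho .$$
In this section $o(1)$ denotes a quantity that tends to $0$ as $r\to\infty$, uniformly for
$h_0\le h\le\ez_0r$, and $r$ is always assumed to be large. In particular $L\le\ez_0r$. Write
$$\zeta=z_\rho(u),\qquad\psi=x_n-Z,\qquad B=B'_{r/2}.$$
On $\Gamma$ we have $|\zeta|\le L$ and $\zeta=Z+o(1)$. By \eqref{hyp} and connectedness,
\begin{equation}\label{sign}
u<\alpha\ \text{ in }B_r\cap\{x_n<-h-L\},\qquad u>\beta\ \text{ in }B_r\cap\{x_n>h+L\}.
\end{equation}

\medskip\noindent{\bf Step 1: the height of first contact.}
For $\xi\in B$ and $-r/10\le t\le2h$, consider the center $y=(\xi,t-\rho)$. For $|s|\le L$,
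\begin{equation}\label{ball}
|x-y|\le\rho+s\quad\Longleftrightarrow\quad x_n-s\le t-\frac{|x-(\xi,t+s)|^2}{2(\rho+s)} .
\end{equation}
Suppose that $x\in\Gamma\setminus\overline{B_r}$ satisfies \eqref{ball}. Since $|(\xi,t+s)|\le2r/3$, the last term is at least
$|x|^2/(36\rho)\ge(K+4)h|x|^2/r^2$. By \eqref{hyp} we get
\begin{equation}\label{far}
Z(x)-s\le t-4h .
\end{equation}
This fails for $s=\zeta(x)$. So no contact point lies outside $\overline{B_r}$.

Inequality \eqref{far} also fails for $s=L$ and $t=-r/10$. Together with \eqref{sign}, this shows that for $t=-r/10$ the ball
$\overline{B_{\rho+L}(y)}$ misses $\Gamma$. It contains $(\xi,-r/10)$, so $u<\alpha$ on it. By Lemma \ref{corr}, $y$ is
admissible when $t=-r/10$.

For $x\in\Gamma\cap\overline{B_r}$, the inequality $|x-y|>\rho+\zeta(x)$ is equivalent to
$$t<H_x(\xi):=x_n+\rho-\sqrt{(\rho+\zeta(x))^2-|x'-\xi|^2}.$$
Define
$$H(\xi)=\min_{x\in\Gamma\cap\overline{B_r}}H_x(\xi),\qquad y(\xi)=(\xi,H(\xi)-\rho),$$
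and let $x(\xi)$ be a point where the minimum is attained. Observe that
$$H_x(x')=\psi(x)+o(1),\qquad H_x(\xi)\ge\psi(x)+\frac{|x'-\xi|^2}{4\rho}-o(1).$$
By \eqref{sign}, each vertical line over $B$ meets $\Gamma\cap B_r$. Hence
\begin{equation}\label{H}
|H|<2h,\qquad|x(\xi)'-\xi|\le\frac{4r}{\sqrt\Lambda},\qquad H(\xi)\ge\psi(x(\xi))-o(1).
\end{equation}
As $t$ increases from $-r/10$, no contact occurs before $t=H(\xi)$. So $y(\xi)$ is a limit of admissible points, and
$x(\xi)$ is a contact point for it. Finally, $|DH_x|\le C\delta$ and $D^2H_x\le(2/\rho)\,{\rm Id}$ in $B$. Thus $H$ is Lipschitz
and semiconcave, with the same bounds.

\medskip\noindent{\bf Step 2: a second order inequality.}
By Alexandrov's theorem there is a Borel set $G\subset B$ of full measure at whose points $H$ has a second order Taylor
expansion and $DH$ is differentiable relative to its domain. Fix $\xi_0\in G$. Let $x_0=x(\xi_0)$, let $N$ be its normal, and put
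$d=\rho+\zeta(x_0)$. For $(x,\xi)$ near $(x_0,\xi_0)$, Step 1 gives
\begin{equation}\label{two}
\rho+\zeta(x)\le|x-y(\xi)|,\qquad\text{with equality at }(x_0,\xi_0).
\end{equation}
Hence $D\zeta(x_0)=N$ and $D^2\zeta(x_0)[N,N]\le0$, and $N$ is the upward unit normal to the graph of $H$ at $\xi_0$.

Let $Y_i=(\eta_i,DH\cdot\eta_i)$, $1\le i\le m$, be orthonormal principal directions of this graph, with principal curvatures
$k_i=N_nD^2H[\eta_i,\eta_i]$. Take $\xi=\xi_0+s\eta_i$ and $x=x_0+s\tau Y_i$ in \eqref{two}, and expand to second order in $s$. We obtain
\begin{equation}\label{sec}
\tau^2D^2\zeta(x_0)[Y_i,Y_i]\le\frac{(1-\tau)^2}{d}-k_i\qquad\text{for all }\tau\in\rr .
\end{equation}
Put $\rho_*=\rho-2L<d$ and $\mu_i=1-\rho_*k_i$. The choice $\tau=0$ shows that $\mu_i>0$. The choice $\tau=\mu_i$ gives
$$\rho_*D^2\zeta(x_0)[Y_i,Y_i]\le\frac{(1-\mu_i)^2-(1-\mu_i)}{\mu_i^2}=1-\frac1{\mu_i}.$$
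Sum over $i$, and use \eqref{touch} and $D^2\zeta[N,N]\le0$. This yields $\sum_i(1/\mu_i-1)\le2\delta$. Since
$1-\mu\le-\log\mu\le1/\mu-1$ for $\mu>0$, we conclude that
\begin{equation}\label{key}
\sum_{i=1}^mk_i\le\frac{2\delta}{\rho_*},\qquad\prod_{i=1}^m\mu_i\ge e^{-2\delta}.
\end{equation}
The first inequality and the bounds at the end of Step 1 give
\begin{equation}\label{super}
\Delta H=\frac1{N_n}\sum_ik_i+\frac{D^2H[DH,DH]}{1+|DH|^2}\le\frac{C\delta}\rho\quad\text{in }G .
\end{equation}
By semiconcavity, $\Delta H\le C\delta/\rho$ also holds in $B$ in the sense of distributions.

\medskip\noindent{\bf Step 3: the contact map.}
For $\xi\in G$ let $N(\xi)$ be the normal above, and put
$$X(\xi)=y(\xi)+\rho_*N(\xi),\qquad T(\xi)=X(\xi)'.$$
The point $X(\xi)$ lies on the open segment from $y(\xi)$ to $x(\xi)$, within $3L$ of $x(\xi)$. By \eqref{H},
$T(G)\subset B^*:=B'_{r/2+5r/\sqrt\Lambda}\subset B'_{3r/4}$.

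The map $T$ is injective. Indeed, let $\xi_1\ne\xi_2$, and use subscripts for the corresponding points. By the
definition of $H$ we have $|x_1-y_2|\ge|x_1-y_1|=|x_1-X_1|+\rho_*$. Hence $|X_1-y_2|\ge\rho_*$, and equality would force
$y_2=y_1$. So $|X_1-y_2|>|X_2-y_2|$. Both $X_1$ and $X_2$ are higher than $y_2$. If $X_1'=X_2'$, it follows that $X_1$ is
strictly higher than $X_2$. Exchanging the indices gives a contradiction.

The differential of $X$ maps $\eta_i$ to $\mu_iY_i$. So $DT\,\eta_i=\mu_i\eta_i$ and $\det DT=\prod_i\mu_i$. Since $T$ is
differentiable relative to $G$, the set $G$ is a countable union of Borel sets on which $T$ is Lipschitz. The area formula and
\eqref{key} give
\begin{equation}\label{abp}
|T(A)|\ge e^{-2\delta}|A|\qquad\text{for every Borel set }A\subset G .
\end{equation}

Apply Steps 1--3 to $a+b-u(x',-x_n)$ and reflect back. This produces upper objects $\bar H,\bar x,\bar G,\bar T$. They satisfy
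\eqref{abp}, $\bar T(\bar G)\subset B^*$, and
$$|\bar H|<2h,\qquad\Delta\bar H\ge-C\delta/\rho,\qquad\bar H(\xi)\le\psi(\bar x(\xi))+o(1).$$
By the definitions of $H$ and $\bar H$,
\begin{equation}\label{trap}
H(x')-o(1)\le\psi(x)\le\bar H(x')+o(1)\qquad\text{for }x\in\Gamma\cap\overline{B_r}\text{ with }x'\in B .
\end{equation}

\medskip\noindent{\bf Step 4: the two heights are close.}
We claim that
\begin{equation}\label{L1}
\int_B(\bar H-H)\,d\xi\le C(\Lambda^{-1/2}+\delta)\,h\,r^m .
\end{equation}
Let $J(x')$ be the integral of $e(u)$ over the vertical chord of $B_r$ above $x'$. Since
$e(u)\ge\sqrt{2W(u)}\,|u_{x_n}|$ and $I$ is $\delta$-adapted, \eqref{sign} gives $J\ge(1-\delta)\sigma$ in $B'_{(1-2\ez_0)r}$. On the other hand,
$\int J\,dx'\le(1+\ez_0)\sigma\omega r^m$. Hence
\begin{equation}\label{bad}
|\mathcal B|\le C\delta r^m,\qquad\text{where }\mathcal B=\{x'\in B^*:J(x')\ge3\sigma/2\}.
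\end{equation}

For $\xi\in G$ let $S(\xi)$ be the vertical segment with center $X(\xi)$ and a fixed half-length $L'$. By Lemma \ref{cont},
$$Z(x(\xi)+w)=Z(x(\xi))+N(\xi)\cdot w+o(1)\qquad\text{for }|w|\le L'+3L .$$
We draw two conclusions. First, since $N_n\ge1/2$, we can fix $L'$, depending only on $W$ and $L$, so that
$$\int_{S(\xi)}e(u)\,dx_n\ge3\sigma/4 .$$
Second, $|N(\xi)-e_n|\le Cr/\rho=C\Lambda h/r$ and $h\ge h_0$, so
$$|\psi-\psi(x(\xi))|\le o(1)\,h\quad\text{on }S(\xi).$$
The segments $\bar S(\bar\xi)$, $\bar\xi\in\bar G$, have the same properties. All these segments lie in $B_r$.

If $T(\xi)=\bar T(\bar\xi)\notin\mathcal B$, then $S(\xi)$ and $\bar S(\bar\xi)$ must intersect. In that case \eqref{H} and its upper
counterpart give $\bar H(\bar\xi)\le H(\xi)+\delta h$. Thus, for each $s\in\rr$, the subsets
$$T(G\cap\{H\le s\})\qquad\text{and}\qquad\bar T(\bar G\cap\{\bar H>s+\delta h\})$$
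of $B^*$ intersect only within $\mathcal B$. By \eqref{abp} and \eqref{bad},
$$|\{H\le s\}|+|\{\bar H>s+\delta h\}|\le e^{2\delta}(|B^*|+|\mathcal B|)\le|B|+C(\Lambda^{-1/2}+\delta)r^m .$$
In other words, $|\{\bar H-\delta h>s\}|\le|\{H>s\}|+C(\Lambda^{-1/2}+\delta)r^m$. Integrating over $s\in[-3h,3h]$ proves
\eqref{L1}.

\medskip\noindent{\bf Step 5: conclusion.}
Let $\eta=\Lambda^{-1/2}+\delta\Lambda$, and define $U(\xi)=H(r\xi)/h$ and $\bar U(\xi)=\bar H(r\xi)/h$ in $B'_{1/2}$. By
\eqref{super}, \eqref{trap} and \eqref{L1},
$$\Delta U\le C\eta,\qquad\Delta\bar U\ge-C\eta,\qquad\bar U-U\ge-\eta,\qquad\int_{B'_{1/2}}(\bar U-U)\le C\eta .$$
The mean value inequality gives $\bar U-U\le C\eta$ in $\overline{B'_{1/4}}$. Let $V$ be the harmonic function in $B'_{1/4}$ with
boundary values $U$. Then $|V|\le2$, and the maximum principle gives $V\le U+C\eta$ and $\bar U\le V+C\eta$. By \eqref{trap},
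$$|\psi(x)-hV(x'/r)|\le C\eta h\qquad\text{for }x\in\Gamma\cap B_{r/4}.$$
Since $0\in\Gamma$ and $\psi(0)=0$, we have $|V(0)|\le C\eta$. Let $\tilde\nu$ be the unit vector in the direction of
$(-\frac hrDV(0),1)$. These two vectors differ by at most $C(h/r)^2$, and $|\tilde\nu-e_n|\le C_1h/r$. Taylor's formula for $V$ gives,
for $\theta<1/8$,
$$|x\cdot\tilde\nu-Z|\le C(\theta^2+\eta)h\qquad\text{in }\Gamma\cap\overline{B_{\theta r}}.$$
Here $C$ depends only on $n$. Choose $\theta$ with $C\theta^2\le\theta^{3/2}/2$. Then choose $\Lambda$ large and $\delta$ small so
that $C\eta\le\theta^{3/2}/2$. The proof is complete. \qed

\section{Proofs of Theorem \ref{main}, Corollary \ref{liou} and Theorem \ref{sym}}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K=K(n)$ be the constant found below, and let $\delta,\ez_0$ be given by Proposition \ref{imp}. We may take $\ez_0$ small
in terms of $\theta$ and $C_1$. Choose $\ez\le\ez_0$ with $2\ez_1\le\ez_0$. All these constants depend only on $n$.
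Assume \eqref{gap}, fix a $\delta$-adapted interval, and apply Lemma \ref{flat}.

Fix $h_0>0$ and let $R$ be large. For $j\in\mathbb Z$ put $r_j=\theta^jR$ and $h_j=\ez_0\theta^{3j/2}R$. Let $k_*$ be the first
index with $h_{k_*}<h_0$. Then
\begin{equation}\label{last}
r_{k_*}\ge\theta\,(h_0/\ez_0)^{2/3}R^{1/3},
\end{equation}
so all the radii $r_j$, $j\le k_*$, are as large as we wish. We construct unit vectors $\nu_j$, $j\le k_*$, such that
\begin{equation}\label{ind}
\begin{gathered}
|x\cdot\nu_j-Z|\le h_j\ \text{ in }\Gamma\cap\overline{B_{r_j}},\qquad|\nu_j-\nu_{j-1}|\le C_2\,h_{j-1}/r_{j-1},\\
u(-r_j\nu_j/2)<\alpha,\qquad u(r_j\nu_j/2)>\beta,
\end{gathered}
\end{equation}
where $C_2=C_2(n)\ge C_1$. For $j\le0$ take $\nu_j=\nu(r_j)$, and use \eqref{caps} and \eqref{drift}.

Suppose that \eqref{ind} holds for $j\le k$, where $0\le k<k_*$. If $x\in\Gamma$ and $r_{j+1}<|x|\le r_j$ with $j<k$, then
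$$|x\cdot\nu_k-Z|\le h_j+C_2r_j\sum_{i\ge j}\frac{h_i}{r_i}\le Ch_j=Ch_k\Big(\frac{r_j}{r_k}\Big)^{3/2}
\le Kh_k\frac{|x|^2}{r_k^2}$$
with $K=K(n)$. So Proposition \ref{imp} applies and gives $\nu_{k+1}$. The signs at $\pm r_{k+1}\nu_{k+1}/2$ follow from
\eqref{sign} at radius $r_k$. This completes the induction.

Thus $|x\cdot\nu_{k_*}-Z|\le h_0$ in $\Gamma\cap B_{r_{k_*}}$. Let $R\to\infty$, using \eqref{last}, and then let $h_0\to0$. By
compactness of the sphere, $Z=x\cdot\nu$ on $\Gamma$ for some unit vector $\nu$. Since $\Gamma$ is a neighborhood of $0$,
unique continuation gives $u=g(x\cdot\nu)$ in $\rn$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{liou}]
Suppose that $u$ is nonconstant. The energy bound forces $\min_{[a,b]}W=0$, so $W$ has the normalization of Section 1
and $\Theta(u)<\infty$. By Lemma \ref{wells}(ii), $a=-1$ and $b=1$. Then $\Theta(u)<\sigma(u)$, contrary to Theorem \ref{main}.
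\end{proof}

\begin{proof}[Proof of Theorem \ref{sym}]
By Theorem \ref{main} it suffices to show that $\Theta(u)=\sigma$. We follow the classical blow-down argument, and check that it
needs no hypothesis on $f$.

\medskip\noindent{\bf Case (i).}
Let $\mathcal K\subset B_{R_1}$. Compare $u$ with a function that equals a zero of $W$ in $B_{R-1}\setminus B_{R_1+1}$ and
agrees with $u$ outside $B_R\setminus B_{R_1}$. This gives $\Theta(u)<\infty$. By Lemma \ref{wells}, $W$ vanishes on $[a,b]$ exactly at
$a$ and $b$.

Let $u_R(x)=u(Rx)$ and $\mu_R=R\,e(u)(Rx)\,dx$. The Modica--Mortola theorem \cite{m87} holds for continuous potentials with two
zeros. It gives, along a sequence $R\to\infty$,
$$u_R\to a+(b-a)\chi_E\ \text{ in }L^1_{\rm loc},\qquad\mu_R\rightharpoonup\mu\ge\sigma|D\chi_E| .$$
It also gives, for every set $\tilde E$ of finite perimeter in a smooth bounded domain, functions
$v_R\to a+(b-a)\chi_{\tilde E}$ with values in $[a,b]$ whose rescaled energies tend to $\sigma$ times the perimeter of $\tilde E$.

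Suppose that $\tilde E=E$ near the boundary of an annulus centered at $0$. Near each boundary sphere, interpolate between $v_R$
and $u_R$ across a shell of thickness $1/R$. As $W$ is Lipschitz, the cost is at most a constant times the sum of the two rescaled energies in
the shell and of $R\int_{\rm shell}|u_R-v_R|$. The number of disjoint shells available is comparable to $R$, so for one of them the cost tends to $0$.
Minimality now shows that $\mu=\sigma|D\chi_E|$ and that $E$ minimizes perimeter, first in $\rn\setminus\{0\}$. Both
facts extend across the origin, because $\mu(B_t)=\Theta(u)\omega t^m$. The same identity shows that $E$ is a nontrivial minimizing
cone of density $\Theta(u)/\sigma$.

Up to this point $n$ was arbitrary. For $n\le7$, Simons' theorem \cite{si,gi} says that $E$ is a half-space. Hence $\Theta(u)=\sigma$.

\medskip\noindent{\bf Case (ii).}
As in \cite{aac,jm}, $u$ minimizes the energy in every ball among functions lying between $u^-$ and $u^+$. Indeed, a
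minimizer $v$ in this class, with the boundary values of $u$, solves the equation because $u^\pm$ do. By the strong maximum
principle it lies strictly between $u^-$ and $u^+$. Sliding the translates $u(\cdot+se_n)$ from $s=\pm\infty$ to $s=0$ gives $v=u$.

The quantities $p^\pm=W(u^\pm)-\frac12|Du^\pm|^2$ are nonnegative constants. Moreover $W\ge p^\pm$ on the closed range of $u^\pm$,
and $\E(u^\pm;B_R)=p^\pm|B_R|+O(R^m)$. As in \cite{ac},
$$\Big|\frac d{ds}\E(u(\cdot+se_n);B_R)\Big|\le\|Du\|_\infty\int_{\partial B_R}u_{x_n}(\cdot+se_n)\,d\mathcal H^m .$$
Integrating in $s$ gives $\E(u;B_R)=\E(u^\pm;B_R)+O(R^m)$. Hence $p^+=p^-=:p_0$.

If $t\in[a,b]$ lies in neither closed range, then $u^-<t<u^+$. Comparing $u$ with a function equal to $t$ in $B_{R-1}$ gives
$W(t)\ge p_0$. Thus $W\ge p_0$ on $[a,b]$, and so $p_0=0$.

Let $\Phi'=\sqrt{2W}$. For suitable unit vectors $\nu^\pm$, the inequality $e(v)\ge\nu^\pm\cdot D\Phi(v)$ is then an equality for
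$v=u^\pm$. So $u^\pm$ are minimizers. Consequently, replacing a competitor $v$ for $u$ by $\min\{\max\{v,u^-\},u^+\}$ does not increase
its energy. Hence $u$ is a minimizer.

Case (i) now gives a minimizing cone $E$ of density $\Theta(u)/\sigma$, and here $\partial_n\chi_E\ge0$. It remains to treat $n=8$. Then $\partial E$ is
smooth away from $0$ \cite{gi}, and its link is connected by Frankel's theorem. The last component $\phi\ge0$ of its normal solves
$\Delta\phi+|\mathrm{II}|^2\phi=0$ on the link, where $\mathrm{II}$ is the second fundamental form. If $\phi>0$, integration gives $\mathrm{II}=0$.
Otherwise $\phi\equiv0$, and $E$ is invariant under translations in $x_n$, so $\partial E$ is smooth at $0$ too. In both cases $E$ is a half-space,
and $\Theta(u)=\sigma$.
\end{proof}

\section*{Appendix \ A smooth potential with infinitely many wells}

For $|t|<1$ put $s=1/(1-t^2)$ and
$$W(t)=e^{-s}\big(\sin^2s+e^{-s^2}\big),$$
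and let $W(t)=0$ for $|t|\ge1$. Then $W\in C^\infty(\rr)$, it is positive in $(-1,1)$, and it vanishes to infinite order at $\pm1$.
We have $W=e^{-k\pi-k^2\pi^2}$ at $s=k\pi$, whereas $W\ge e^{-(k+1/2)\pi}$ at $s=(k\pm\frac12)\pi$.

So $W$ has infinitely many local minima accumulating at $\pm1$, and each of them is a stable constant solution. Near $\pm1$,
$W$ is not comparable to any monotone function. Theorems \ref{main} and \ref{sym} apply to $f=-W'$, with the same $\ez(n)$ as for
$f(t)=t-t^3$.

\end{document}
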